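# Classifiability of simple twisted groupoid C\*-algebras over finite-dimensional spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a simple, separable, nuclear, non-elementary C\*-algebra is 𝒵-stable if it has a C\*-diagonal with finite-dimensional spectrum. If it has a Cartan subalgebra with finite-dimensional spectrum, it is stably finite or purely infinite. Our method allows isotropy on sets of positive measure. It shows that every simple non-elementary twisted Deaconu–Renault C\*-algebra over a finite-dimensional space is classifiable, in every rank. Some restriction on isotropy is necessary: we construct a simple nuclear C\*-algebra that is not 𝒵-stable and has a Cartan subalgebra with Cantor spectrum. We also construct a simple twisted group C\*-algebra of an amenable group that is not 𝒵-stable and has more than one trace, answering a question of Bédos and Omland.

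## 1. Introduction

Armstrong, Brownlowe and Sims [ABS] determined when a twisted Deaconu–Renault C\*-algebra is simple. Their motivation was that twisted groupoids supply models for classifiable C\*-algebras. Here *classifiable* means simple, separable, nuclear, 𝒵-stable and satisfying the UCT. Every classifiable algebra has such a model [Li], and even has a C\*-diagonal [ES]. We address the converse question: when is a simple twisted groupoid C\*-algebra classifiable?

### Previous results

Glasner and Liu [GL] proved comparison for actions of amenable groups on compact zero-dimensional spaces. They deduced 𝒵-stability for free minimal actions of amenable groups on finite-dimensional compact metrizable spaces.

Elek and Timár [ET] and Liu, Ma and Wu [LMW] proved comparison theorems for minimal amenable *ample* groupoids. They obtain pure infiniteness when there is no invariant measure, and otherwise obtain regularity through almost finiteness or almost elementariness. Earlier dichotomy theorems for groupoids and higher-rank graphs assumed almost unperforation of a type semigroup [RS, PSS, KMP].

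Geffen, Hua and Kranz [GHK] proved comparison for Deaconu–Renault groupoids of single local homeomorphisms of finite-dimensional spaces.

### New results

All groupoids are second countable, locally compact, Hausdorff and étale. We write X for the unit space of G and describe twists by Fell line bundles L. Consider the following condition.

> **(∗)** There is a continuous cocycle c from G to a countable discrete abelian group such that, for every invariant Radon measure μ on X, the map c is injective on the isotropy group $G_x^x$ for μ-almost every x.

Principal and essentially free groupoids satisfy (∗) with c = 0. Every Deaconu–Renault groupoid satisfies it with its degree cocycle.

**Theorem A.** *Let G be amenable, minimal and effective, with dim X < ∞. Let L be any twist and put $A=C_r^*(G,L)$.*

1. *If X has no nonzero invariant Radon measure, then A is purely infinite. Otherwise A is stably finite.*
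2. *If (∗) holds, then A is elementary or classifiable.*

The space X need not be compact or totally disconnected.

**Corollary B.** *Let A be simple, separable, nuclear and non-elementary.*

1. *If A has a Cartan subalgebra with finite-dimensional spectrum, then A is stably finite or purely infinite.*
2. *If A has a C\*-diagonal with finite-dimensional spectrum, then A is classifiable.*

Li's models for unital stably finite classifiable algebras are principal and have finite-dimensional unit spaces [Li]. So, for unital stably finite A as in Corollary B, **classifiability is equivalent to having a C\*-diagonal with finite-dimensional spectrum.**

For the algebras of [ABS], effectiveness is not needed.

**Theorem C.** *Let $\mathbb N^k$ act by local homeomorphisms on a second countable, locally compact Hausdorff space X of finite dimension. Let L be any twist over the Deaconu–Renault groupoid $G_T$. If $C^*(G_T,L)$ is simple, then it is elementary or classifiable. It is then purely infinite exactly when X has no nonzero $G_T$-invariant Radon measure.*

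By [KPS], this covers every simple twisted C\*-algebra of a row-finite higher-rank graph without sources.

Finite dimension cannot be dropped from Theorems A(2) and C, even for minimal homeomorphisms [GK]. We show that (∗) cannot be dropped either.

**Theorem D.**

1. *There is an amenable, minimal, effective groupoid with Cantor unit space and abelian isotropy whose C\*-algebra is not 𝒵-stable.*
2. *There are a countable, locally virtually abelian group Γ and a 2-cocycle σ such that $C_r^*(\Gamma,\sigma)$ is simple, is not 𝒵-stable, and has more than one tracial state.*

Bédos and Omland asked whether simplicity of $C_r^*(\Gamma,\sigma)$ implies uniqueness of the trace, as it does for trivial σ [BO, §2.3]. Part (2) gives a negative answer.

The proof of Theorem A has two parts. Sections 2 and 3 show that functions supported on sets of small measure are small in the Cuntz semigroup. Sections 4 and 5 build approximately central matrix algebras off such a set. Section 2 overlaps with [GL, ET, LMW]. We give a full proof because we need a version without minimality or freeness.

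### Standard facts

The algebra $C_r^*(G,L)$ is nuclear if and only if G is amenable [Ta]. In that case it equals the full algebra and satisfies the UCT [BL]. It is simple if G is minimal and effective, and its simplicity forces G to be minimal. Amenability passes to open subgroupoids and to transformation groupoids [ADR]. Separable Cartan pairs correspond to twists over effective groupoids [Re], and C\*-diagonals to twists over principal groupoids [Ku].

We write $G_x=s^{-1}(x)$, write $\theta_t$ for the partial homeomorphism induced by an open bisection t, and write ≾ for Cuntz subequivalence.

## 2. Comparison in ample groupoids

Let H be an amenable groupoid with totally disconnected unit space Y. For $f,g\in C_c(Y,\mathbb N)$, write $f\preceq g$ if there are compact open bisections $t_1,\dots,t_m$ with
$$f=\sum_i1_{s(t_i)},\qquad \sum_i1_{r(t_i)}\le g.$$
This is the preorder of the type semigroup of H.

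A *graph in H* consists of a compact open vertex set V ⊂ Y and finitely many compact open bisections $t_i$ with sources and ranges in V. Its edges are the pairs (i,γ) with $\gamma\in t_i$. Each edge has two *ends*, at s(γ) and at r(γ). Loops and multiple edges are allowed, and the degree of a vertex is the number of ends at it. An orientation declares one end of each edge outgoing and the other incoming. It is *clopen* if this choice is locally constant.

The *label* of a path is the product of the arrows it traverses. A path is *reduced* if it never backtracks along an edge. The ends at a vertex are ordered by their indices, so choices among them can be made locally constant. We may also use several copies of a vertex, by taking the product of H with a finite pair groupoid.

**Lemma 2.1.** *Every graph in H has a clopen orientation in which every vertex of degree at least 3 has an outgoing end.*

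*Proof.* Call a vertex a *sink* if it has degree at least 3 and no outgoing end.

*Step 1: an initial orientation.* The open subgroupoid H′ with unit space V generated by the edges is amenable. So there is a locally constant $w\in C_c(H')_+$ such that
$$\sum_{\eta\in H'_x}w(\eta)=1,\qquad \sum_{\eta\in H'_{s(\gamma)}}|w(\eta)-w(\eta\gamma^{-1})|<\tfrac16$$
for every x ∈ V and every γ that is an edge or the inverse of an edge. Choose R ≥ 1 such that every arrow in supp w labels a reduced path of length at most R.

For an end e at x, let $B(e)\subset H'_x$ be the set of labels of reduced paths of length between 1 and R that leave x through e. Put $\beta(e)=\sum_{\eta\in B(e)}w(\eta)$. This function is locally constant. Declare the source end e of an edge incoming if β(e) ≥ 1/2, and outgoing otherwise.

Call z *tree-like* if distinct reduced paths from z of length at most R+1 have distinct endpoints. We claim that a tree-like vertex is not a sink.

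Consider an edge with ends e at z and e′ at z′, and let γ be its label from z to z′. Suppose that w(η) > 0 and $w(\eta\gamma^{-1})>0$. Then η and $\eta\gamma^{-1}$ label reduced paths p from z and p′ from z′, of length at most R and with the same endpoint. Either p starts with e or p′ starts with e′. Otherwise the edge followed by p′ would be a second reduced path from z to that endpoint. Hence
$$\beta(e)+\beta(e')\ge\sum_\eta\min\{w(\eta),w(\eta\gamma^{-1})\}>\tfrac56.$$
It follows that every incoming end e at z has β(e) > 1/3. The sets B(e) for distinct ends at z are disjoint, so z has at most two incoming ends. This proves the claim.

*Step 2: removing the other sinks.* We use shortest augmenting paths, as in the Hopcroft–Karp algorithm and its Borel version [EL]. Call a vertex *rich* if it has at least two outgoing ends. An *augmenting path* is a directed path from a rich vertex to a sink. Reversing a simple augmenting path creates no new sink and no new rich vertex.

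Suppose there is no augmenting path of length less than ℓ. Those of length ℓ are then simple, and they form a compact totally disconnected space. Partition that space into finitely many clopen families, each consisting of pairwise vertex-disjoint paths. Treat the families in turn, reversing those members that are still augmenting. The orientation remains clopen.

Let d(v) be the directed distance from the rich vertices to v before these reversals. An edge that has been reversed decreases d. So at every stage d increases by at most one along each directed edge, vanishes on rich vertices, and is at least ℓ on sinks. An augmenting path of length at most ℓ therefore has length exactly ℓ and uses no reversed edge. It was thus augmenting at all earlier stages, and would have been reversed when its family was treated. So none remains.

Carry this out for ℓ = 1, …, R+1, and suppose that a sink z remains. By induction on length, every reduced path from z of length at most R+1 is directed towards z, and each of its vertices other than z has exactly one outgoing end. Such a path is determined by its endpoint, by following outgoing ends. So z is tree-like. By Step 1 it was not initially a sink, which is a contradiction. ∎

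The next reduction comes from distributed degree splitting [GH+].

**Lemma 2.2.** *Every graph in H has a clopen orientation in which the in-degree and out-degree of each vertex differ by at most 5.*

*Proof.* Induct on the maximum degree. If it is at most 5, any orientation works.

Otherwise, temporarily split each vertex of degree at least 6 into two vertices of degree at least 3, and apply Lemma 2.1. This selects two outgoing ends at each such vertex v, and no edge is selected twice. Replace the two edges selected at v by one edge joining their other ends, labelled by the appropriate product.

The result is a graph in H in which every degree that was at least 6 has dropped by two, and the other degrees are unchanged. Orient it by induction and undo the replacements. Each replacement restores one incoming and one outgoing end at its vertex v. ∎

**Proposition 2.3.** *Let E ⊂ Y be compact open and let $g\in C_c(Y,\mathbb N)$. If $6\cdot2^j1_E\preceq2^jg$ for some j ≥ 0, then $1_E\preceq g$.*

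*Proof.* We show that $q1_E\preceq2f$ implies $q'1_E\preceq f$ for some integer q′ ≥ 0 with q′+5 ≥ (q+5)/2. Applying this j times proves the proposition.

Put F = {(y,i) : 1 ≤ i ≤ f(y)}. The hypothesis gives a map E × {1,…,q} → F that is at most two-to-one and is implemented by finitely many compact open bisections. Regard a point of F with two preimages as an edge between the corresponding points of E. Regard a point with one preimage as an edge from the corresponding point of E to a new vertex of degree one.

Every point of E has degree q. By Lemma 2.2 it has at least (q−5)/2 outgoing edges. Each edge is outgoing at only one end, so this gives the required subequivalence. ∎

## 3. Sets of small measure are Cuntz small

In Sections 3–5, G, L and A are as in Theorem A, and d = dim X. If X has an isolated point, then it is a single discrete orbit, G is principal, and A is elementary. We therefore assume that X has no isolated points.

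Fix a nonzero $g_0\in C_c(X)_+$, and let 𝓜 be the set of invariant Radon measures with $\mu(g_0)=1$. By minimality these measures have full support and are uniformly bounded on each compact set. So 𝓜 is vaguely compact. Put
$$\bar\mu(Z)=\sup_{\mu\in\mathcal M}\mu(Z),$$
with value 0 if 𝓜 is empty.

Call a relatively compact Borel set P a *Jordan set* if $\bar\mu(\partial P)=0$. Jordan sets form a ring. If P is Jordan and $\overline P\subset s(t)$, then $\theta_t(P)$ is Jordan. For Jordan P, the function μ ↦ μ(P) is continuous on 𝓜.

**Lemma 3.1.**

1. *A Borel set that meets every orbit in a finite set is null for every μ ∈ 𝓜.*
2. *X has a countable base of open Jordan sets.*
3. *A compact set Z with $\bar\mu(Z)<\delta$ has an open Jordan neighbourhood O with $\bar\mu(O)<\delta$.*

*Proof.* (1) After a countable Borel partition, we may assume that the set Z meets each orbit at most once. Let U be nonempty, open and relatively compact. Every orbit [z] meets U in an infinite set. Invariance gives
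$$\int_Z|[z]\cap U|\,d\mu(z)=\int_U|[u]\cap Z|\,d\mu(u)\le\mu(U)<\infty,$$
so μ(Z) = 0.

(2) This is the usual general position argument for small boundaries; compare [Lin]. Let K be compact, and let $\theta_0,\dots,\theta_d$ be induced by bisections defined near K, with the sets $\theta_i(K)$ disjoint. Since dim K ≤ d, the functions $f\in C_0(X,\mathbb R)$ for which $(f\theta_0,\dots,f\theta_d)$ omits the value (1/2,…,1/2) on K form a dense open set.

Countably many such data account for all (d+1)-tuples of distinct points in a common orbit. So for generic f, the level set {f = 1/2} meets each orbit at most d times, and {f > 1/2} is Jordan by (1). Taking such f close to bump functions gives a base.

(3) Take a decreasing sequence of open Jordan neighbourhoods with intersection Z, and use compactness of 𝓜. ∎

**Lemma 3.2.** *X is a union of at most d+1 invariant zero-dimensional subspaces.*

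*Proof.* Let Y be an invariant subspace of dimension at most e. Choose a countable base of Y whose boundaries in Y have dimension at most e−1. Let Y′ be the saturation of the union of these boundaries. It is a countable union of relatively closed sets of dimension at most e−1, so dim Y′ ≤ e−1 by the countable sum theorem. The complement Y∖Y′ is invariant and has a base of clopen sets. Now use induction. ∎

We use the following Goodearl–Handelman criterion [OPR, Proposition 2.1]. Let x, y lie in a positively preordered abelian monoid, with x ≤ my for some m. Suppose that ν(x) < 1 for every additive, order-preserving map ν into [0,∞] with ν(y) = 1. Then (k+1)x ≤ ky for all large k.

**Proposition 3.3.** *For each nonzero $b\in A_+$ there is δ > 0 such that f ≾ b whenever $f\in C_c(X)_+$ and $\bar\mu(\operatorname{supp}f)<\delta$.*

*Proof. Step 1: replacing b by a function.* Let $\mathbb E:A\to C_0(X)$ be the canonical faithful expectation. Points with trivial isotropy are dense, so we can choose such a point x and ε > 0 with $\mathbb E(b)(x)>2\varepsilon$. Choose $a\in C_c(G,L)$ with ‖a−b‖ < ε. A bump function ψ at x with sufficiently small support satisfies $\psi a\psi=\psi^2\mathbb E(a)$. Hence
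$$0\ne h:=(\psi^2\mathbb E(b)-2\varepsilon)_+\precsim b.$$

The set {h > 0} contains d+1 distinct points of one orbit. So there is a nonzero $g\in C_c(X)_+$ with $g^{\oplus(d+1)}\precsim b$. Put U = {g > 0}, and choose a nonempty open set $U_0$ with compact closure in U. Choose δ > 0 with $6\delta\le\mu(U_0)$ for all μ ∈ 𝓜.

Suppose that Z = supp f satisfies $\bar\mu(Z)<\delta$, and take O as in Lemma 3.1(3).

*Step 2: passing to an ample groupoid.* Let Y be one of the subspaces in Lemma 3.2. Fix a countable base of open bisections, closed under inverses, on which L is trivial. Since Y is zero-dimensional, there is a countable ring 𝓡 of relatively clopen subsets of Y, each relatively compact in X, with the following properties. Closures are taken in X.

- If K is compact and O′ ⊃ K is open, then some D ∈ 𝓡 satisfies K∩Y ⊂ D and $\overline D\subset O'$.
- If t is a basic bisection, D ∈ 𝓡 and $\overline D\subset s(t)$, then $\theta_t(D)\in\mathcal R$.

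Let $\widehat Y$ be the Stone space of 𝓡. Its compact open sets are the sets $\widehat D$ for D ∈ 𝓡. Send an ultrafilter to the unique point in the closures of all its members. This defines a continuous proper map $\pi:\widehat Y\to X$. The maps $D\mapsto\theta_t(D)$ define an action of G on $\widehat Y$ with anchor π. The groupoid $H=G\ltimes\widehat Y$ is ample and amenable.

Choose E, F ∈ 𝓡 with
$$Z\cap Y\subset E,\quad \overline E\subset O,\qquad U_0\cap Y\subset F,\quad\overline F\subset U.$$
Then $\widehat E\subset\pi^{-1}(O)$ and $\pi^{-1}(U_0)\subset\widehat F$. By minimality of G, the class of $\widehat F$ is an order unit in the type semigroup of H.

A state normalized at this class is therefore given by an invariant Radon measure ν on $\widehat Y$. Its push-forward is a positive multiple of a member of 𝓜. Hence $6\nu(\widehat E)<\nu(\widehat F)$. The criterion above gives $6\cdot2^j1_{\widehat E}\preceq2^j1_{\widehat F}$ for large j. Proposition 2.3 now gives $1_{\widehat E}\preceq1_{\widehat F}$.

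*Step 3: returning to X.* We have obtained a finite partition $E=\bigsqcup E_i$ in 𝓡 and basic bisections $t_i$ such that the sets $\theta_{t_i}(E_i)$ are disjoint subsets of F. Disjoint relatively open subsets of a subspace of a metrizable space extend to disjoint open sets. So we can shrink the $t_i$ to open bisections with disjoint ranges in U whose sources still cover Z∩Y.

Do this for each Y. We obtain at most d+1 finite families of bisections whose sources together cover Z. Write $f=\sum f_i$ using a partition of unity subordinate to these sources. Since L is trivial on $t_i$, the function $f_i$ is Cuntz equivalent to $f_i\circ\theta_{t_i}^{-1}$. Within one family these translates are orthogonal and supported in U. Therefore $f\precsim g^{\oplus(d+1)}\precsim b$. ∎

**Proof of Theorem A(1).** If μ ∈ 𝓜, then $\mu\circ\mathbb E$ is a faithful, densely defined, lower semicontinuous trace, so A is stably finite. If 𝓜 is empty, then faf ≾ f ≾ b for all $f\in C_c(X)_+$ and all $a,b\in A_+$ with b ≠ 0. Hence a ≾ b, and A is purely infinite. ∎

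In the purely infinite case A is a Kirchberg algebra. It absorbs $\mathcal O_\infty$ and hence 𝒵. So for Theorem A(2) we may assume that 𝓜 is nonempty.

## 4. Matrix units that are almost central in measure

Assume (∗) and 𝓜 ≠ ∅. We work in the convolution \*-algebra of bounded Borel sections of L with relatively compact support, represented on $\bigoplus_x\ell^2(G_x,L)$. A *monomial* is a section that vanishes off a bisection. Its operator norm is its supremum norm. For μ ∈ 𝓜 put
$$\|b\|_\mu=\int_X\sum_{\gamma\in G_x}|b(\gamma)|\,d\mu(x).$$
Since μ is invariant, this seminorm is preserved by adjoints. It does not increase under left or right multiplication by a monomial contraction.

Fix n ≥ 1 and a finite self-adjoint set $\mathcal F\subset C_c(G,L)$ of contractions. Assume that each a ∈ 𝓕 is supported in an open bisection on which c has a constant value c(a). Such elements span a dense subspace of A.

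Choose an open Jordan set $D_a\supset s(\operatorname{supp}a)$ whose closure lies in the source of that bisection. Let $\theta_a$ be the induced map, restricted to $D_a$. Let $X_0$ be a nonempty open Jordan set containing the sources and ranges of all the sets supp a.

A *tower system* is a system of n×n matrix units that is a finite orthogonal sum of systems of the form $(u_i1_Pu_j^*)_{i,j}$. Here P is Jordan, the $u_i\in C_c(G,L)$ are monomials with $u_i^*u_i=1$ near $\overline P$, and the images of P under the $u_i$ are disjoint. These images are the *levels*. The n images of one point of P form a *column*.

**Proposition 4.1.** *For each η > 0 there is a tower system $(e_{ij})$ with $\sum_ie_{ii}=1_M$ for some $M\subset X_0$, such that*
$$\mu(X_0\setminus M)<\eta,\qquad\|[a,e_{ij}]\|_\mu<\eta$$
*for all a ∈ 𝓕, all i, j and all μ ∈ 𝓜.*

The main difficulty is that the fixed-point set of a bisection can be nowhere dense and still have positive measure. The next lemma lets us thicken such a set at an arbitrarily small cost.

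**Lemma 4.2.** *Let C ⊂ V, with C compact and V open and relatively compact. Let $\lambda_1,\dots,\lambda_q$ be induced by open bisections and defined on V. Suppose they fix C pointwise and commute near C. For every Jordan set W ⊂ V and every η > 0, there is a Jordan set P with C∩W ⊂ P ⊂ W and*
$$\sum_p\bar\mu\{y\in P:\lambda_py\notin P\}\le\eta.$$

*Proof.* We may assume q ≥ 1. Choose an open set Ω ⊃ ∂W with $\bar\mu(\Omega)<\eta/(2q)$. Each point of C lies in Ω, in the interior of W, or in the exterior of W. So C has an open neighbourhood O ⊂ V such that every $\lambda_p$ maps (O∩W)∖Ω into W.

Choose J with $\bar\mu(V)/J<\eta/(2q)$. Let Q be a Jordan neighbourhood of C so small that all words of length at most qJ in the $\lambda_p$ are defined on $\overline Q$, map it into O, and do not depend there on the order of their letters. Put
$$P_0=\bigcup_{0\le j_1,\dots,j_q<J}\lambda_1^{j_1}\cdots\lambda_q^{j_q}(Q).$$

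Fix $\lambda=\lambda_p$ and write $P_0=\bigcup_{j<J}\lambda^j(Q')$, where Q′ is the union over the other exponents. Let $D=\{z\in Q':\lambda^Jz\notin P_0\}$. The points that λ moves out of $P_0$ form the set $\lambda^{J-1}(D)$.

The sets $\lambda^j(D)$ for 0 ≤ j < J are disjoint. Indeed, if $\lambda^jz=\lambda^{j'}z'$ with z, z′ ∈ D and j′ < j, then $\lambda^Jz=\lambda^{J-j+j'}z'\in P_0$, which is false. These sets lie in V, so $\bar\mu(\lambda^{J-1}D)\le\bar\mu(V)/J$.

Take $P=P_0\cap W$. A point that λ moves out of P lies in $\lambda^{J-1}(D)\cup\Omega$, and the estimate follows. ∎

### Patterns

Fix δ > 0 and a countable base of open Jordan sets. Fix also a countable set 𝒰 of monomials in $C_c(G,L)$ such that every arrow has a neighbourhood on which some member of 𝒰 has modulus one.

A *pattern* consists of:

- an integer N ≥ 1 and elements $u_{il}\in\mathcal U$ for i ≤ n and l ≤ N, inducing maps $\theta_{il}$;
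- basic open sets V′, V with $\overline{V'}\subset V$;
- a set I of triples (a,m,l), with a ∈ 𝓕 and m, l ≤ N.

Writing $a^i_{lm}=u_{il}^*\,a\,u_{im}$, we require three conditions.

**(P1)** We have $u_{il}^*u_{il}=1$ near $\overline V$, and the nN sets $\theta_{il}(V)$ are disjoint.

**(P2)** The maps $\lambda=\theta_{il}^{-1}\theta_a\theta_{im}$, for i ≤ n and (a,m,l) ∈ I, are defined on V. They commute near the set C of their common fixed points in $\overline{V'}$.

**(P3)** For all y ∈ V, a ∈ 𝓕 and i, j ≤ n,
$$\sum_{l,m}\ \sum_{\gamma\in G_y,\ r(\gamma)\in V}|(a^i_{lm}-a^j_{lm})(\gamma)|<\delta.$$

There are countably many patterns. Call a pair (a,m) *external* if no triple (a,m,l) belongs to I.

For a pattern and a Borel set $Y\subset X_0$, let W(Y) be the set of y ∈ V such that all the points $\theta_{il}(y)$ lie in Y and
$$\#\{(a,i,m):(a,m)\text{ external},\ \theta_{im}y\in D_a,\ \theta_a\theta_{im}y\in Y\}<\delta nN.$$
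If Y is Jordan, so is W(Y). For fixed y, membership in W(Y) depends only on which of finitely many points belong to Y.

**Lemma 4.3.** *If $Y\subset X_0$ is Borel and μ(Y) > 0 for some μ ∈ 𝓜, then some pattern has C∩W(Y) ≠ ∅.*

*Proof.* The orbit equivalence relation on Y is amenable, hence hyperfinite modulo a μ-null set [CFW]. So it has a Borel subequivalence relation 𝓔 with finite classes such that
$$\sum_a\mu\{y\in Y\cap D_a:\theta_ay\in Y\setminus[y]_{\mathcal E}\}<\delta\mu(Y).$$
Averaging over classes shows that the classes E satisfying
$$\#\{(a,y):y\in E\cap D_a,\ \theta_ay\in Y\setminus E\}<\delta|E|\tag{4.1}$$
cover a set of positive measure.

Say that E has *type* $(N,I,g_1,\dots,g_N)$ if it has an enumeration $y_1,\dots,y_N$ such that $I=\{(a,m,l):y_m\in D_a,\ \theta_ay_m=y_l\}$ and, for each l, there is an arrow from $y_1$ to $y_l$ with c-value $g_l$. There are countably many types. So the classes of some one type that satisfy (4.1) cover a Borel set T of positive measure.

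By Lemma 3.1(1) and (∗), there is a point x whose orbit meets T in an infinite set and for which c is injective on $G_x^x$. Choose distinct classes $E_i=\{y_{i1},\dots,y_{iN}\}\subset T$, i ∈ ℕ, in this orbit, enumerated according to the type. Choose arrows $\gamma_{il}$ from x to $y_{il}$ with $c(\gamma_{il})=h_i+g_l$ for some $h_i$. Choose $u_{il}\in\mathcal U$ of modulus one near $\gamma_{il}$.

The restriction of $a^i_{lm}$ to $G_x^x$ is supported on arrows with c-value $c(a)+g_m-g_l$. There is at most one such arrow, and it does not depend on i. So the tuples $(a^i_{lm}|_{G_x^x})_{a,l,m}$ form a bounded sequence in a fixed finite-dimensional space. We can therefore choose n indices, relabelled 1,…,n, such that
$$\sum_{l,m}\sum_{\gamma\in G_x^x}|(a^i_{lm}-a^j_{lm})(\gamma)|<\delta\qquad(a\in\mathcal F,\ i,j\le n).$$

We check (P1)–(P3) for a sufficiently small basic neighbourhood V of x. Condition (P1) holds because the points $y_{il}$ are distinct.

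The maps in (P2) come from bisections through elements of the abelian group $G_x^x$. The commutator of two such bisections contains the unit x. Since X is open in G, the maps commute near x.

For (P3), choose $\psi\in C_c(X,[0,1])$ that equals 1 near x and vanishes at the range of every non-isotropy arrow of $G_x$ in the support of some $a^i_{lm}$. There are only finitely many such arrows. The function
$$y\mapsto\sum_{l,m}\sum_{\gamma\in G_y}\psi(r(\gamma))\,|(a^i_{lm}-a^j_{lm})(\gamma)|$$
is continuous and is less than δ at x. This gives (P3).

Take V′ containing x. Then x ∈ C, and (4.1) gives x ∈ W(Y). ∎

### Proof of Proposition 4.1

We use a greedy exhaustion in the style of Ornstein and Weiss. List the patterns in a sequence in which each occurs infinitely often, and put $Y_0=X_0$.

At stage t ≥ 1, apply Lemma 4.2 to the t-th pattern and the set $W=W(Y_{t-1})$. This gives a Jordan set $P_t$ with
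$$C\cap W\subset P_t\subset W,\qquad\sum_\lambda\bar\mu\{y\in P_t:\lambda y\notin P_t\}\le2^{-t}\delta.$$
The sum runs over the indexed family of maps in (P2). Define
$$Q_i^t=\bigsqcup_l\theta_{il}(P_t),\qquad e^t_{ij}=\sum_lu_{il}1_{P_t}u_{jl}^*,\qquad Y_t=Y_{t-1}\setminus\bigcup_iQ_i^t.$$
Each $Q_i^t$ lies in $Y_{t-1}$, and all these sets are Jordan.

*The remainder becomes uniformly small.* Suppose that $Y_\infty=\bigcap_tY_t$ has positive measure for some μ ∈ 𝓜. Lemma 4.3 gives a pattern and a point $x\in C\cap W(Y_\infty)$. Then $x\in W(Y_t)$ for all large t. At a later occurrence of this pattern, the point $\theta_{11}(x)\in Y_\infty$ is removed, which is absurd.

So $\mu(Y_t)$ decreases to zero for every μ ∈ 𝓜. By Dini's theorem the convergence is uniform. Choose T with $\bar\mu(Y_T)<\delta$, and put $e_{ij}=\sum_{t\le T}e^t_{ij}$ and $M=X_0\setminus Y_T$.

*The commutators are small.* Fix μ ∈ 𝓜 and put
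$$\ell_t=\sum_{a,i}\|1_{Y_{t-1}\setminus Q_i^t}\,a\,1_{Q_i^t}\|_\mu.$$
By the definition of W, the external pairs contribute at most $\delta nN\mu(P_t)$. For any other pair, a point $y\in P_t$ contributes only if the corresponding λ moves it out of $P_t$. Hence
$$\ell_t\le\delta\,\mu(Y_{t-1}\setminus Y_t)+2^{-t}\delta,\qquad\text{so}\qquad\sum_t\ell_t\le\delta(\mu(X_0)+1).$$

Let a′ be the block-diagonal part of a for the partition of $X_0$ into $Y_T$ and the sets $Q_i^t$ with t ≤ T. An arrow between different blocks is counted in $\ell_t$, for a or for $a^*$, at the first stage t at which one of its endpoints is removed. Thus $\|a-a'\|_\mu\le2\sum_t\ell_t$.

Direct multiplication gives
$$[a',e_{ij}]=\sum_{t\le T}\sum_{l,m}u_{il}1_{P_t}(a^i_{lm}-a^j_{lm})1_{P_t}u_{jm}^*,$$
where each inner sum uses the t-th pattern. By (P3), this has seminorm at most $\delta\sum_t\mu(P_t)\le\delta\mu(X_0)$. Altogether,
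$$\|[a,e_{ij}]\|_\mu\le\delta\,(5\bar\mu(X_0)+4).$$
Taking δ small enough proves the proposition. ∎

## 5. 𝒵-stability

We use the theorem of Castillejos, Li and Szabó [CLS], which extends work of Hirshberg–Orovitz and Matui–Sato. A simple, separable, nuclear C\*-algebra A ≠ ℂ is 𝒵-stable if the following holds. For every finite $F\subset A$, ε > 0, n ≥ 1 and nonzero $a_0,b\in A_+$, there is a completely positive contractive order zero map $\varphi:M_n\to A$ such that
$$(a_0(1-\varphi(1))a_0-\varepsilon)_+\precsim b$$
and ‖[φ(z),a]‖ < ε for all a ∈ F and all contractions $z\in M_n$.

We can approximate $a_0$ by $fa_0$, with $f\in C_c(X,[0,1])$. So it suffices to do the following. Given 𝓕, $X_0\supset\operatorname{supp}f$ and n as in Section 4, and given ε and b, find φ with
$$\|[a,\varphi(E_{ij})]\|\le3\varepsilon\quad(a\in\mathcal F),\qquad f(1-\varphi(1))f\precsim b.\tag{5.1}$$
Here $E_{ij}$ are the standard matrix units. We obtain φ by multiplying a tower system by a slowly varying function, as in [Ke].

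**The bad set.** Fix an integer m ≥ 1/ε and a number κ > 0, to be specified at the end. Take $(e_{ij})$ from Proposition 4.1, and put
$$\omega(x)=\sum_{a,i,j}\sum_{\gamma\in G_x}|[a,e_{ij}](\gamma)|.$$
Let $N_0$ be the union of the boundaries of the levels, and let
$$N_1=N_0\cup\bigcup_a\{x\in s(\operatorname{supp}a):\theta_ax\in N_0\}.$$
The set $N_1$ is compact and null, and ω is continuous off $N_1$. Therefore
$$Z_0=N_1\cup\overline{X_0\setminus M}\cup\{\omega\ge\varepsilon\}$$
is compact. By Markov's inequality, $\bar\mu(Z_0)\le\eta+n^2|\mathcal F|\eta/\varepsilon$. Choose η so that this is less than κ.

**The cut-off function.** Given a compact set $Z_t\supset Z_0$, choose an open Jordan set $O_t\supset Z_t$ with $\bar\mu(O_t)<\bar\mu(Z_t)+\kappa$. Choose a continuous $\psi_t:X\to[0,1]$ that vanishes near $Z_t$ and equals 1 off $O_t$.

For y ∈ M, let $h_t(y)$ be the minimum of $\psi_t$ on the column of y. Put $h_t=0$ off M. This function is continuous off $N_0$. It vanishes near $N_0$, because $h_t\le\psi_t$. So it is continuous.

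Let $O_t'$ be the union of $O_t$ and all columns that meet $O_t$. This is a Jordan set with $\bar\mu(O_t')\le n\bar\mu(O_t)$, and $h_t=1$ on $X_0\setminus O_t'$. Let $Z_{t+1}$ be the closure of
$$O_t'\cup\bigcup_a\theta_a(D_a\cap O_t').$$
Then $\bar\mu(Z_{t+1})\le n(1+|\mathcal F|)(\bar\mu(Z_t)+\kappa)$. Hence $\bar\mu(Z_m)\le K\kappa$, where K depends only on m, n and |𝓕|.

Put $h=\frac1m\sum_{t=0}^{m-1}h_t$. This function is constant on columns, vanishes near $Z_0$, and equals 1 on $X_0\setminus Z_m$.

Let y, y′ be the endpoints, in either order, of an arrow on which some a ∈ 𝓕 is nonzero. If $h_{t+1}(y')>0$, then $y'\notin Z_{t+1}$. So $y\notin O_t'$ and $h_t(y)=1$. It follows that |h(y)−h(y′)| ≤ 1/m. Thus ‖[a,h]‖ ≤ ε.

**The order zero map.** Define $\varphi(E_{ij})=e_{ij}h$. These sections are continuous because h vanishes near $N_0$. Since h commutes with the matrix units, φ is completely positive, contractive and of order zero, and φ(1) = h. We have
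$$[a,e_{ij}h]=[a,e_{ij}]h+e_{ij}[a,h].$$
The first term is supported on two bisections and has values of modulus at most ε, so its norm is at most 2ε. The second term has norm at most ε.

Finally, f(1−h)f is supported in $Z_m$. If κ is chosen so that Kκ is less than the constant in Proposition 3.3, then f(1−h)f ≾ b. This proves (5.1), and with it **Theorem A(2)**. ∎

**Proof of Corollary B.** Write $A=C_r^*(G,L)$, where X is the spectrum of the given subalgebra. Then G is effective, minimal and amenable. In the diagonal case G is principal, so (∗) holds. Apply Theorem A. ∎

## 6. Deaconu–Renault groupoids

The groupoid $G_T$ is amenable [SW, Lemma 3.5], and its $\mathbb Z^k$-valued degree cocycle is injective on every isotropy group. So Theorem C is a special case of the following result.

**Theorem 6.1.** *Let G be amenable, with dim X < ∞. Suppose that a continuous cocycle c from G to a finitely generated abelian group Γ is injective on every isotropy group. If $A=C_r^*(G,L)$ is simple, then A is elementary or classifiable. It is then purely infinite exactly when X has no nonzero invariant Radon measure.*

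*Proof.* The groupoid G is minimal. If it is effective, apply Theorem A. Otherwise we replace it by another model for A. The construction is a form of Mackey analysis; compare [IK+] and the spectral action of [ABS].

Choose a non-unit arrow in the interior of the isotropy, with c-value p ≠ 0. The interior isotropy arrows with c-value p form an open bisection. Its source is invariant because Γ is abelian, so its source is all of X. Its powers form a clopen normal subgroupoid 𝒮 ≅ X × S, where S = ⟨p⟩.

Since S is cyclic, $C^*(\mathcal S,L)$ is commutative. Its spectrum X′ consists of the characters χ of the fibres $C^*(\mathcal S_x,L)$. Locally X′ is a product of an open subset of X with $\widehat S$. So the projection X′ → X is proper, and dim X′ ≤ dim X + 1.

Conjugation gives an action of G on X′ under which 𝒮 acts trivially. Put $G'=(G/\mathcal S)\ltimes X'$. Define a twist L′ by taking its fibre over (γ𝒮,χ) to be
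$$\Big(\bigoplus_{\gamma'\in\gamma\mathcal S}L_{\gamma'}\Big)\Big/\operatorname{span}\{vw-\chi(w)v\},$$
where v ranges over the direct sum and w over the fibres of L on $\mathcal S_{s(\gamma)}$. This quotient is one-dimensional. Multiplication, involution and local trivializations are inherited from L.

For $f\in C_c(G,L)$, let $\widehat f(\gamma\mathcal S,\chi)$ be the class of $\sum_{\gamma'\in\gamma\mathcal S}f(\gamma')$. The map $f\mapsto\widehat f$ is a \*-homomorphism into $C_c(G',L')$. By amenability it extends to a homomorphism $A\to C_r^*(G',L')$.

On $C^*(\mathcal S,L)$ this homomorphism is the Gelfand transform, so its range contains $C_0(X')$. For each arrow of G′, the range also contains a section that is supported in a bisection and is nonzero at that arrow. So the homomorphism is surjective. It is injective because A is simple.

The groupoid G′ is amenable because A is nuclear. The induced cocycle G′ → Γ/S is injective on isotropy, since an isotropy arrow of G with c-value in S belongs to 𝒮. So (G′,L′) satisfies the hypotheses of the theorem, with Γ replaced by a proper quotient.

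Subgroups of Γ satisfy the ascending chain condition. After finitely many repetitions we therefore reach an effective groupoid, and Theorem A applies.

A nonzero invariant Radon measure on the final unit space pushes forward to one on X. So if X has none, A is purely infinite. If X has one, then composing it with the canonical expectation gives a nonzero densely defined trace, and A is not purely infinite. ∎

## 7. The counterexamples

Both examples use Villadsen's Chern class obstruction [Vi].

**Lemma 7.1.** *Let $A=\overline{\bigcup A_n}$ be an increasing union with a common unit, where $A_1=C(\mathbb T^4)$. Suppose that for each n there is a unital homomorphism $\pi_n:A_n\to M_{r_n}(C((\mathbb T^4)^{K_n}))$, with $K_n\ge\frac34r_n$, such that*
$$\pi_n(f)(y_1,\dots,y_{K_n})=\operatorname{diag}(f(y_1),\dots,f(y_{K_n}),\rho_n(f))\qquad(f\in A_1),$$
*where $\rho_n$ does not depend on the $y_i$. Then A is not 𝒵-stable.*

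*Proof.* Let p be a projection over $A_1$ that represents a rank-two bundle ξ with $c_2(\xi)\ne0$. For large m we have (m+1)[1] ≤ m[p], since the difference of the ranks exceeds half the dimension of the base.

If A is 𝒵-stable, then its Cuntz semigroup is almost unperforated [Rø]. So 1 ≾ p over A, and hence over some $A_n$. Apply $\pi_n$ and drop the subscripts. The sum of $\xi^{\times K}$ and a trivial bundle of rank 2(r−K) then has a trivial subbundle of rank r. Its complement has rank r < 2K and has the same Chern classes as $\xi^{\times K}$. This contradicts $c_{2K}(\xi^{\times K})\ne0$. ∎

### Proof of Theorem D(1)

Put $\Lambda_1=\mathbb Z^4$ and $\Lambda_{n+1}=\Lambda_n^{k_n+1}$, with coordinate inclusions $\iota_0,\dots,\iota_{k_n}$. Define finite alphabets
$$W_n=\{1,\dots,k_n\}\sqcup\Lambda_n/(n+1)\Lambda_n.$$
Choose the $k_n$ successively so large that $\prod_nk_n/|W_n|\ge3/4$.

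Let $\Lambda_n$ act on $W_n$, trivially on the first part and by translation on the second. For a letter w in the second part, put $\iota_w=\iota_0$. The rule
$$g(w\xi)=(gw)(\iota_w(g)\xi)$$
recursively defines actions of $\Lambda_n$ on $X_n=\prod_{j\ge n}W_j$.

Let $G_n$ be the product of $\Lambda_n\ltimes X_n$ with the pair groupoid on $W_1\times\dots\times W_{n-1}$. Its arrow (v,v′,g,ξ) goes from v′ξ to v(gξ) in the Cantor set $X_1$. The map
$$(v,v',g,w\xi)\mapsto(v(gw),\,v'w,\,\iota_w(g),\,\xi)$$
embeds $G_n$ as an open subgroupoid of $G_{n+1}$.

The union $G=\bigcup G_n$ is Hausdorff, ample and amenable, and it has abelian isotropy. It contains tail equivalence, so it is minimal.

To see that G is effective, take $0\ne g\in\Lambda_n$ and a cylinder in $X_n$. After g has acted on a word, it acts on the remaining tail as an element of some $\Lambda_m$ with the same nonzero coordinates as g. For large m this element is not in $(m+1)\Lambda_m$, so it moves a letter of $W_m$. Thus g does not fix the cylinder pointwise.

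Let $r_n=|W_1|\cdots|W_{n-1}|$ and $A_n=M_{r_n}\otimes C^*(\Lambda_n)\subset C_r^*(G_n)$. The identity
$$u_g=\sum_{w\in W_n}E_{gw,w}\otimes u_{\iota_w(g)}$$
shows that $A_n\subset A_{n+1}$. The union of the $A_n$ is dense in $C_r^*(G)$.

The dual of $\Lambda_n$ is a product of copies of $\mathbb T^4$, indexed by the words $(i_1,\dots,i_{n-1})$ with $0\le i_j\le k_j$. Let $\pi_n$ be restriction to the subtorus on which every coordinate whose index contains a 0 equals 1. Lemma 7.1 applies, with $K_n=k_1\cdots k_{n-1}$. ∎

### Proof of Theorem D(2)

**The groups.** We choose inductively integers $d_n$, powers of two $N_n$, and finite sets $\Omega_n$ of size $r_n$. Start with $d_1=4$, $N_1=2$ and $r_1=1$.

Let $U_n$ be the group of $N_n$-th roots of unity. Let $\Delta_n\subset M_{r_n}(C(\mathbb T^{d_n}))$ be the group of diagonal matrices whose entries are characters of $\mathbb T^{d_n}$ multiplied by elements of $U_n$. Put $S_n=\operatorname{Sym}(\Omega_n)$, and let $E_n=\Delta_n\rtimes S_n$ be the resulting group of monomial matrices.

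Let $X_n$ be the set of characters of $\Delta_n$ that restrict to the identity on the scalars $U_n$. Explicitly,
$$X_n=\Big\{(y_\omega,m_\omega)_{\omega\in\Omega_n}\in(\mathbb T^{d_n}\times\mathbb Z/N_n)^{\Omega_n}:\sum_\omega m_\omega=1\Big\}.$$
It is a coset of a group $X_n^0$, which is the product of a torus and a finite 2-group. Fix a translation-invariant metric on it.

For a power of two $N_{n+1}>N_n$, put $D_n=\{\chi\in X_n:\chi^{N_{n+1}}=1\}$. This is an $S_n$-invariant coset of the $N_{n+1}$-torsion subgroup $D_n^0$ of $X_n^0$. Choose $N_{n+1}$ so large that every coset of $D_n^0$ in $X_n$ has 1/n-dense image in each $X_j$, j ≤ n, under the restriction maps.

Let $\rho_n'$ be the representation of $E_n$ on $\ell^2(D_n)$ in which $\Delta_n$ acts by evaluation and $S_n$ acts by permutations. Put
$$d_{n+1}=k_nd_n,\qquad\Omega_{n+1}=(\{1,\dots,k_n\}\times\Omega_n)\sqcup D_n.$$
Choose the $k_n$ even and so large that $r_{n+1}\ge N_{n+1}|D_n|$ and $\prod_nk_nr_n/r_{n+1}\ge3/4$. Note that $r_{n+1}$ is even. Embed $E_n$ in $E_{n+1}$ by
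$$u\mapsto\operatorname{diag}(u(y_1),\dots,u(y_{k_n}),\rho_n'(u)).$$
This embedding fixes scalars, maps $\Delta_n$ into $\Delta_{n+1}$, and maps $S_n$ into $S_{n+1}$. The restriction map $X_{n+1}\to X_n$ is an open surjection.

Let $\Gamma=\bigcup E_n/\bigcup U_n$, and let σ be a 2-cocycle of this central extension. The group Γ is locally virtually abelian, hence amenable. The algebra $A=C_r^*(\Gamma,\sigma)$ is therefore universal for representations of $\bigcup E_n$ in which each scalar acts as itself. So
$$A=C(X)\rtimes S=\overline{\bigcup_nA_n},$$
where $X=\varprojlim X_n$, $S=\bigcup S_n$ and $A_n=C(X_n)\rtimes S_n$.

**Simplicity.** Take a point $(y_\omega,m_\omega)_\omega\in X_{n+1}$. Since $r_{n+1}\ge N_{n+1}|D_n|$, some value m occurs at least $|D_n|$ times among the $m_\omega$. Since $r_{n+1}$ is even and $\sum m_\omega=1$, some value m′ of the opposite parity also occurs.

Permute the coordinates so that one position $\chi\in D_n$ carries m′ and all other positions in $D_n$ carry m. Now vary χ, keeping the coordinates outside $D_n$ fixed. The entries of $\rho_n'$ are constant functions, so the restriction of the permuted character to $\Delta_n$ has the form $\psi\chi^{m'-m}$, with ψ independent of χ.

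The exponent m′−m is odd and $D_n^0$ is a finite 2-group. So these restrictions fill a coset of $D_n^0$. Thus, for every n, the image in $X_n$ of each S-orbit contains such a coset. By the choice of $N_{n+1}$, the action of S on X is minimal.

A nontrivial element of $S_n$ fixes a point of $X_n$ only if two of its torus coordinates agree. Its fixed set is therefore nowhere dense in $X_n$, and hence in X. So the action is topologically free, and A is simple [AS].

**𝒵-stability and traces.** The defining representation of $E_n$ gives a homomorphism $\pi_n:A_n\to M_{r_n}(C(\mathbb T^{d_n}))$. It satisfies the hypothesis of Lemma 7.1 with $K_n=k_1\cdots k_{n-1}$. So A is not 𝒵-stable.

Compose $\pi_n$ with evaluation at the identity of the torus and with the normalized matrix trace. A limit of these traces along a free ultrafilter is a tracial state τ on A. Let $z\in E_1$ be a coordinate function. At least three quarters of the diagonal entries of $\pi_n(z)$ equal 1 at the identity, so Re τ(z) ≥ 1/2. But z represents a nontrivial element of Γ, on which the canonical trace vanishes. Hence A has more than one tracial state. ∎

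## References

- [ABS] B. Armstrong, N. Brownlowe, A. Sims, *Simplicity of twisted C\*-algebras of Deaconu–Renault groupoids*, arXiv:2109.02583.
- [ADR] C. Anantharaman-Delaroche, J. Renault, *Amenable groupoids*, Monogr. Enseign. Math. 36, 2000.
- [AS] R. Archbold, J. Spielberg, *Topologically free actions and ideals in discrete C\*-dynamical systems*, Proc. Edinburgh Math. Soc. 37 (1994).
- [BL] S. Barlak, X. Li, *Cartan subalgebras and the UCT problem*, Adv. Math. 316 (2017).
- [BO] E. Bédos, T. Omland, *On reduced twisted group C\*-algebras that are simple and/or have a unique trace*, arXiv:1606.02637.
- [CFW] A. Connes, J. Feldman, B. Weiss, *An amenable equivalence relation is generated by a single transformation*, Ergodic Theory Dynam. Systems 1 (1981).
- [CLS] J. Castillejos, K. Li, G. Szabó, *On tracial 𝒵-stability of simple non-unital C\*-algebras*, arXiv:2108.08742.
- [EL] G. Elek, G. Lippner, *Borel oracles. An analytical approach to constant-time algorithms*, Proc. Amer. Math. Soc. 138 (2010).
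- [ES] S. Evington, P. Sibbel, *Every classifiable simple C\*-algebra has a C\*-diagonal*, arXiv:2611.04648.
- [ET] G. Elek, Á. Timár, *The almost finite–purely infinite dichotomy for minimal amenable ample groupoids*, arXiv:2610.06713.
- [GH+] M. Ghaffari, J. Hirvonen, F. Kuhn, Y. Maus, J. Suomela, J. Uitto, *Improved distributed degree splitting and edge coloring*, Distrib. Comput. 33 (2020).
- [GHK] S. Geffen, S. Hua, J. Kranz, *Dynamical comparison for local homeomorphisms*, arXiv:2608.13000.
- [GK] J. Giol, D. Kerr, *Subshifts and perforation*, J. Reine Angew. Math. 639 (2010).
- [GL] E. Glasner, C. Liu, *Comparison and almost finiteness for actions of amenable groups*, arXiv:2609.23702.
- [IK+] M. Ionescu, A. Kumjian, J. Renault, A. Sims, D. Williams, *C\*-algebras of extensions of groupoids by group bundles*, J. Funct. Anal. 280 (2021).
- [Ke] D. Kerr, *Dimension, comparison, and almost finiteness*, J. Eur. Math. Soc. 22 (2020).
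- [KMP] B. Kwaśniewski, R. Meyer, A. Prasad, *Type semigroups for twisted groupoids and a dichotomy for groupoid C\*-algebras*, arXiv:2502.17190.
- [KPS] A. Kumjian, D. Pask, A. Sims, *On twisted higher-rank graph C\*-algebras*, Trans. Amer. Math. Soc. 367 (2015).
- [Ku] A. Kumjian, *On C\*-diagonals*, Canad. J. Math. 38 (1986).
- [Li] X. Li, *Every classifiable simple C\*-algebra has a Cartan subalgebra*, Invent. Math. 219 (2020).
- [Lin] E. Lindenstrauss, *Lowering topological entropy*, J. Anal. Math. 67 (1995).
- [LMW] C. Liu, X. Ma, J. Wu, *Groupoid strict comparison for ample groupoids: fiberwise supramenability and topological amenability*, arXiv:2610.08511.
- [OPR] E. Ortega, F. Perera, M. Rørdam, *The corona factorization property, stability, and the Cuntz semigroup of a C\*-algebra*, Int. Math. Res. Not. (2012).
- [PSS] D. Pask, A. Sierakowski, A. Sims, *Unbounded quasitraces, stable finiteness and pure infiniteness*, arXiv:1705.01268.
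- [Re] J. Renault, *Cartan subalgebras in C\*-algebras*, Irish Math. Soc. Bull. 61 (2008).
- [Rø] M. Rørdam, *The stable and the real rank of 𝒵-absorbing C\*-algebras*, Internat. J. Math. 15 (2004).
- [RS] T. Rainone, A. Sims, *A dichotomy for groupoid C\*-algebras*, arXiv:1707.04516.
- [SW] A. Sims, D. Williams, *The primitive ideals of some étale groupoid C\*-algebras*, arXiv:1501.02302.
- [Ta] T. Takeishi, *On nuclearity of C\*-algebras of Fell bundles over étale groupoids*, Publ. Res. Inst. Math. Sci. 50 (2014).
- [Vi] J. Villadsen, *Simple C\*-algebras with perforation*, J. Funct. Anal. 154 (1998).
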